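\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\wdim}{wdim}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
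\numberwithin{equation}{section}

\begin{document}
\title[Metric Mean Dimension for Actions on Compact Groups]{Metric Mean Dimension for Actions on Compact Groups, and a Counterexample for General Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a countable sofic group act by automorphisms on a compact metrizable group $X$, which need not be abelian or connected. We prove that the mean dimension and all the $p$-metric mean dimensions of the action equal the von Neumann--L\"uck rank of the cotangent space of $X$ at the identity. This extends theorems of Hayes and of Li--Liang, in which $X$ is abelian. We then show that mean dimension and metric mean dimension do not agree for arbitrary actions: for every $d\geq1$ and $c<\infty$ there is a free $\ZZ^d$-action of mean dimension zero whose metric mean dimension is at least $c$ for every compatible metric. This answers questions of Li and of Lindenstrauss--Tsukamoto, and disproves the conjecture that every system of mean dimension zero is an inverse limit of systems of finite entropy.
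\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mean dimension, due to Gromov \cite{Gromov}, counts the parameters per group element that are needed to describe an orbit of an amenable group. Lindenstrauss and Weiss \cite{LW} attached to each compatible metric a second quantity, the metric mean dimension, which records how fast entropy at scale $\eps$ grows as $\eps\to0$. They proved that it bounds mean dimension from above. Li \cite{Li} carried both notions, and the inequality between them, over to sofic groups.

Algebraic actions form a large class for which the two invariants can be computed. Let $A$ be a countable $\ZZ(\Gamma)$-module with Pontryagin dual $\widehat A$. For amenable $\Gamma$, Li and Liang \cite{LL1} identified both invariants of $\Gamma\actson\widehat A$ with the von Neumann--L\"uck rank $\vr(A)$. For sofic $\Gamma$ and finitely generated $A$, Hayes \cite[Theorem 5.1]{Hayes} proved that the metric mean dimension is $\vr(A)$, as are the $\ell^p$-variants that he introduced. The strongest result in this direction that we know is a later theorem of Li and Liang \cite[Theorem 1.3]{LL2}. It removes finite generation, computes the mean dimension as well, and includes a version for pairs of modules. Recently X.~Li and Liu \cite{LiLiu} showed that the $\ell^p$-variants agree with each other for every action.

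All of these computations use Pontryagin duality. Our main theorem (Theorem \ref{T:main}) applies to an action of a sofic group $\Gamma$ by automorphisms of \emph{any} compact metrizable group $X$. The dual group is replaced by the cotangent space $\cM(X)$ at the identity, which is an $\RR(\Gamma)$-module, and the result is
\[\mdim_\Sigma(X,\Gamma)=\mdim_{\Sigma,M,p}(X,\Gamma)=\vr(\cM(X))\qquad(1\leq p\leq\infty).\]
The value is attained by a bi-invariant metric. Since $\cM(\widehat A)=\RR\otimes_\ZZ A$, this contains Hayes's theorem and the absolute case of the theorem of Li and Liang. Our proof relies on neither.

It is natural to ask whether the first equality needs any algebraic structure. For sofic groups this is \cite[Question 6.6]{Li}, and it is raised again in \cite[Section 6]{Hayes}. For $\ZZ$ it is \cite[Problem 1.6]{LT}, and for amenable groups a positive answer was conjectured by Gutman, Lindenstrauss and Tsukamoto \cite[Section 1]{GLT}. The answer is known to be positive for $\ZZ^d$-actions with the marker property \cite{Lin,GLT,LT}. Gutman, Pessil and Wang \cite{GPW} recently extended this to all $\ZZ$-actions whose mean dimension equals Meyerovitch's dynamical dimension \cite{Mey}.

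We show that the answer in general is negative (Theorem \ref{T:counter}). For every $d\geq1$ there are free $\ZZ^d$-actions of mean dimension zero and arbitrarily large metric mean dimension, whatever metric is used. If one fixed point is allowed, the metric mean dimension can be made infinite. These systems are not inverse limits of systems of finite entropy, which disproves \cite[Conjecture 1.1]{GLT}. A variant shows that the double variational principle fails for general $\ZZ$-actions, which answers \cite[Problem 1.5]{LT} (Corollary \ref{C:dvp}).

Several of our tools come from earlier work. Counting approximate kernels of sofic matrices by spectral measures is the method of \cite{Hayes}. Relative rank, and the use of linear sections to obtain continuous families of microstates, come from \cite{LL2}. What we add for the main theorem is a linearization near the identity, together with a dimension count that needs only approximate kernels.

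The counterexample uses the $\ZZ/q$-index of periodic points, which Tsukamoto, Tsutaya and Yoshinaga \cite{TTY} introduced to study the marker property. Our way of removing periodic points resembles that of Shi \cite{Shi}. Dranishnikov and Levin \cite{DL} used a Borsuk--Ulam theorem to construct a free action of mean dimension zero that embeds in no cubical shift; their action is isometric, so its metric mean dimension is zero. Two steps here are new. First, linear growth of the index forces positive metric mean dimension. We prove this by applying the volume argument of \cite[Theorem 4.2]{LW} to the moduli of Fourier coefficients. Second, mean dimension can be reduced to zero by extensions that lose only a small part of the index.

\subsection{Notation and Terminology}

Acting groups are countable and discrete, modules are left modules, and $\TT=\RR/\ZZ$. Let $\theta$ be a continuous pseudometric on a compact space $Z$. We write $S_\eps(Z,\theta)$ for the least number of sets of diameter at most $\eps$ that cover $Z$. Using $\eps$-dense sets instead changes scales by a bounded factor and affects no dimension below. We write $\wdim_\eps(Z,\theta)$ for the least covering dimension of a compact metrizable space that receives a continuous map from $Z$ with fibers of diameter at most $\eps$. On $Z^d$ we put
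\[\theta_p(\phi,\psi)=\Big(\frac1d\sum_{v=1}^d\theta(\phi(v),\psi(v))^p\Big)^{1/p},\qquad \theta_\infty(\phi,\psi)=\max_v\theta(\phi(v),\psi(v)).\]
For $\xi\in(\RR^d)^l$ we put $\|\xi\|_2^2=\frac1d\sum_{j,v}\xi_j(v)^2$, and $\|\xi\|_\infty$ is the maximum norm.

\section{Preliminaries and the Cotangent Module}

\subsection{Von Neumann--L\"uck Rank}

Let $L(\Gamma)$ be the group von Neumann algebra of $\Gamma$. L\"uck's dimension for $L(\Gamma)$-modules is additive in short exact sequences and continuous under directed unions \cite[Theorem 6.7]{Luck}. For an $\RR(\Gamma)$-module $M$ put
\[\vr(M)=\dim_{L(\Gamma)}\big(L(\Gamma)\otimes_{\RR(\Gamma)}M\big).\]
The rank of a $\ZZ(\Gamma)$-module $A$ is $\vr(A)=\vr(\RR\otimes_\ZZ A)$. For a list $a=(a_1,\dots,a_n)$ in $M$, let $\vr(a|M)$ be the dimension of the submodule of $L(\Gamma)\otimes M$ generated by the elements $1\otimes a_j$.

For $f\in M_{k,l}(\RR(\Gamma))$, let $M_f$ be the quotient of $\RR(\Gamma)^l$ by the submodule generated by the rows of $f$. Then $\vr(M_f)$ is the von Neumann dimension of the kernel of $f\colon\ell^2(\Gamma)^l\to\ell^2(\Gamma)^k$; see \cite[Theorem 6.24]{Luck}.

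\begin{definition}
A \emph{partial presentation} of $a$ consists of a list $b=(b_1,\dots,b_l)$ in $M$ that begins with $a_1,\dots,a_n$, and a matrix $f\in M_{k,l}(\RR(\Gamma))$ with $fb=0$. Let $f^+$ be obtained from $f$ by adding the first $n$ standard basis vectors as rows, and put
\[r(f)=\vr(M_f)-\vr(M_{f^+}).\]
\end{definition}

\begin{lemma}\label{L:presentation}
The infimum of $r(f)$ over all partial presentations of $a$ is $\vr(a|M)$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of the map $L(\Gamma)^n\to L(\Gamma)\otimes M$ given by $a$. Let $K_f\subseteq K$ be the kernel of the map $L(\Gamma)^n\to L(\Gamma)\otimes M_f$ given by the first $n$ generators. The cokernel of the latter map is $L(\Gamma)\otimes M_{f^+}$. By additivity, $r(f)=n-\dim K_f$ and $\vr(a|M)=n-\dim K$. Adjoining further generators and relations exhibits $M$ as a direct limit of modules $M_f$. Tensor products commute with direct limits, so $K$ is the directed union of the corresponding $K_f$.
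\end{proof}

Now fix a sofic approximation $\Sigma=(\sigma_i\colon\Gamma\to S_{d_i})$. We may assume $\sigma_i(e)=\mathrm{id}$, since this changes $\sigma_i(e)$ at only $o(d_i)$ points. Let $\sigma_i(s)$ act on $\RR^{d_i}$ by $(\sigma_i(s)\xi)(v)=\xi(\sigma_i(s)^{-1}v)$. Extending linearly and entrywise gives maps $\sigma_i(f)\colon(\RR^{d_i})^l\to(\RR^{d_i})^k$. Let $V_i(f,\eta)$ be the spectral subspace of $|\sigma_i(f)|$ for the interval $[0,\eta]$. The normalized spectral measures of $|\sigma_i(f)|$ converge weak$^*$ to that of $|f|$ \cite[Lemma 2.6]{Hayes}, and the latter has mass $\vr(M_f)$ at $0$. Hence
\begin{equation}\label{E:spectral}
\inf_{\eta>0}\liminf_{i\to\infty}\frac{\dim V_i(f,\eta)}{d_i}=\inf_{\eta>0}\limsup_{i\to\infty}\frac{\dim V_i(f,\eta)}{d_i}=\vr(M_f).
\end{equation}

\subsection{Preliminaries on Mean Dimension}

Let $\Gamma$ act continuously on a compact metrizable space $X$ with compatible metric $\rho$. For finite $F\subseteq\Gamma$ and $\delta>0$, the space of \emph{microstates} is
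\[\Map(\rho,F,\delta,\sigma_i)=\{\phi\in X^{d_i}:\rho_2(\phi\circ\sigma_i(s),s\phi)\leq\delta\text{ for all }s\in F\}.\]
For a continuous pseudometric $\theta$ on $X$ and $1\leq p\leq\infty$, put
\begin{align*}
\mdim_\Sigma(X,\Gamma)&=\sup_{\eps>0}\inf_{F,\delta}\limsup_{i\to\infty}\frac1{d_i}\wdim_\eps(\Map(\rho,F,\delta,\sigma_i),\rho_\infty),\\
h_p(\eps,\theta)&=\inf_{F,\delta}\limsup_{i\to\infty}\frac1{d_i}\log S_\eps(\Map(\rho,F,\delta,\sigma_i),\theta_p).
\end{align*}
Neither quantity depends on $\rho$. Call $\theta$ \emph{dynamically generating} if its translates separate points. In the definition of $h_p$, any such pseudometric may be used in place of $\rho$ \cite[Lemma 2.14]{Hayes}. The \emph{$p$-metric mean dimension} is
\[\mdim_{\Sigma,M,p}(X,\Gamma)=\inf_\theta\liminf_{\eps\to0}\frac{h_p(\eps,\theta)}{\log(1/\eps)},\]
where $\theta$ runs over dynamically generating continuous pseudometrics. Restricting to compatible metrics gives the same infimum (\cite[Lemma 4.4]{Li}, \cite[Lemma 2.15]{Hayes}). We have $h_p\leq h_\infty$, and by \cite[Theorem 6.1]{Li} and \cite[Corollary 2.19]{Hayes},
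\begin{equation}\label{E:comparison}
\mdim_\Sigma(X,\Gamma)\leq\mdim_{\Sigma,M,p}(X,\Gamma).
\end{equation}
We also use a lemma of Gromov (see \cite[Appendix A]{Tsu}): if $D$ is the closed ball of radius $c$ in a finite-dimensional real normed space $W$, then
\begin{equation}\label{E:Gromov}
\wdim_\eps(D,\|\cdot\|)=\dim W\qquad(0<\eps<c).
\end{equation}

\subsection{The Cotangent Module}

Let $\Gamma$ act by continuous automorphisms on a compact metrizable group $X$. Let $\cN$ be the set of closed normal subgroups $N$ for which $X/N$ is a Lie group, possibly finite. This set is $\Gamma$-invariant and closed under finite intersections. By the Peter--Weyl theorem it contains a sequence $N_1\supseteq N_2\supseteq\cdots$ with trivial intersection. Every $N\in\cN$ contains some $N_k$, because Lie groups have no small subgroups.

Let $\fg_N$ be the Lie algebra of $X/N$. For $N'\subseteq N$ the map $\fg_{N'}\to\fg_N$ is onto, so we may regard $\fg_N^*$ as a subspace of $\fg_{N'}^*$.

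\begin{definition}
The \emph{cotangent module} of $X$ is $\cM(X)=\bigcup_{N\in\cN}\fg_N^*$.
\end{definition}

The Lie algebra $\fg=\varprojlim\fg_N$ is the full linear dual of $\cM(X)$. The exponential maps of the quotients define a continuous map $\exp\colon\fg\to X$. Each $s\in\Gamma$ induces isomorphisms $X/N\to X/sN$, so $\Gamma$ acts linearly on $\fg$ and on $\cM(X)$, with
\[\exp(s\zeta)=s\exp(\zeta),\qquad(sa)(\zeta)=a(s^{-1}\zeta).\]
If $X=\widehat A$, then $\fg=\Hom(A,\RR)$ and $\cM(X)=\RR\otimes_\ZZ A$.

For $a\in\fg_N^*$, put $\widetilde a(x)=a(\log(xN))$ for $x$ near the identity.

\begin{lemma}\label{L:germ}
The germ of $\widetilde a$ at the identity is independent of $N$ and linear in $a$. The germ of $\widetilde{sa}$ is that of $x\mapsto\widetilde a(s^{-1}x)$.
\end{lemma}

\begin{proof}
Near the identity, a homomorphism of Lie groups commutes with the logarithm. Apply this to $X/N'\to X/N$ and to $s\colon X/N\to X/sN$.
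\end{proof}

For $N\in\cN$ choose a faithful finite-dimensional unitary representation $\pi_N$ of $X/N$, and let $\Delta^N(x,y)=\|\pi_N(xN)-\pi_N(yN)\|$, using the operator norm. This is a bi-invariant pseudometric on $X$, and different choices of $\pi_N$ give bi-Lipschitz equivalent ones. If $a_1,\dots,a_n$ is a basis of $\fg_N^*$, there are $C,c>0$ such that
\begin{align}
\Delta^N(\exp\zeta,\exp\zeta')&\leq C\max_j|a_j(\zeta-\zeta')|&&\text{for all }\zeta,\zeta'\in\fg,\label{E:Lip}\\
\Delta^N(\exp\zeta,\exp\zeta')&\geq C^{-1}\max_j|a_j(\zeta-\zeta')|&&\text{if all }|a_j(\zeta)|,|a_j(\zeta')|\leq c.\label{E:coLip}
\end{align}
The first holds because $\|e^S-e^T\|\leq\|S-T\|$ for skew-Hermitian matrices. The second holds because $\pi_N\circ\exp$ is an immersion at $0\in\fg_N$.

By taking direct sums we arrange that $\Delta^{N_k}$ increases with $k$. For a sequence $t=(t_k)$ strictly decreasing to $0$, put $\rho^t=\sup_k\min(t_k,\Delta^{N_k})$. This is a compatible bi-invariant metric on $X$, and for every $k$,
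\begin{equation}\label{E:sandwich}
\min(t_k,\Delta^{N_k})\leq\rho^t\leq\max(t_{k+1},\Delta^{N_k}).
\end{equation}

\section{Linear Microstates}

Fix a partial presentation $(b,f)$ of $a=(a_1,\dots,a_n)$. We think of a vector $\xi\in(\RR^{d_i})^l$ with $\sigma_i(f)\xi$ small as a linear microstate. Write $E\xi=(\xi_1,\dots,\xi_n)$, so that
\[\|\sigma_i(f^+)\xi\|_2^2=\|\sigma_i(f)\xi\|_2^2+\|E\xi\|_2^2.\]
The next proposition says that $E$ detects about $r(f)d_i$ dimensions of linear microstates.

\begin{proposition}\label{P:linear}
Let $\kappa>0$.
\begin{enumerate}
\item[(a)] There is $\tau>0$ such that, for every $\eta>0$ and all large $i$, some subspace $W\subseteq(\RR^{d_i})^l$ of dimension at least $(r(f)-\kappa)d_i$ satisfies
\[\|E\xi\|_2\geq\tau\|\xi\|_2,\qquad\|\sigma_i(f)\xi\|_2\leq\eta\|\xi\|_2\qquad(\xi\in W).\]
\item[(b)] For every $\eps>0$ there is $\eta>0$ such that, for all large $i$, some subspace $W\subseteq(\RR^{d_i})^n$ of dimension at most $(r(f)+\kappa)d_i$ has the following property. If $\|\xi\|_2\leq1$ and $\|\sigma_i(f)\xi\|_2\leq\eta$, then $E\xi$ is within $\|\cdot\|_2$-distance $\eps$ of $W$.
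\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{E:spectral}, choose $\tau$ with $\limsup_i d_i^{-1}\dim V_i(f^+,2\tau)<\vr(M_{f^+})+\kappa/2$. We may assume $\eta\leq\tau$. Put
\[W=V_i(f,\eta)\cap V_i(f^+,2\tau)^\perp.\]
The dimension bound follows from \eqref{E:spectral}. For $\xi\in W$ we have $\|\sigma_i(f)\xi\|_2\leq\eta\|\xi\|_2$, and therefore
\[4\tau^2\|\xi\|_2^2\leq\|\sigma_i(f^+)\xi\|_2^2\leq\tau^2\|\xi\|_2^2+\|E\xi\|_2^2.\]

(b) Choose $0<\tau<1$ with $\limsup_i d_i^{-1}\dim V_i(f,\tau)<\vr(M_f)+\kappa/2$, and let $\eta=\tau\min(\eps,1)/5$. The orthogonal projection $P$ onto $V_i(f,\tau)$ satisfies $\|\xi-P\xi\|_2\leq\tau^{-1}\|\sigma_i(f)\xi\|_2$ for all $\xi$. For $\zeta\in V_i(f^+,\eta)$ this gives $\|\zeta-P\zeta\|_2\leq(\eta/\tau)\|\zeta\|_2\leq\|\zeta\|_2/2$. So $P$ is injective on $V_i(f^+,\eta)$, and
\[\|EP\zeta\|_2\leq(\eta+\eta/\tau)\|\zeta\|_2\leq(4\eta/\tau)\|P\zeta\|_2.\]
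Put $U=PV_i(f^+,\eta)$ and $W=E(V_i(f,\tau)\ominus U)$. The dimension bound again follows from \eqref{E:spectral}. Given $\xi$ as in the statement, write $\xi=(\xi-P\xi)+u+w$ with $u\in U$ and $w\in V_i(f,\tau)\ominus U$. Then $\|u\|_2\leq1$, so $\|E\xi-Ew\|_2\leq5\eta/\tau\leq\eps$.
\end{proof}

\begin{lemma}\label{L:cover}
Let $W\subseteq(\RR^d)^n$ be a subspace and $0<\eps<1$. Let $Z$ be the set of $\zeta$ with $\|\zeta\|_2\leq1$ that are within $\|\cdot\|_2$-distance $\eps$ of $W$. Then
\[S_{4\eps}(Z,\|\cdot\|_\infty)\leq8^{nd}(3/\eps)^{\dim W}.\]
\end{lemma}

\begin{proof}
The unit ball of $W$ is covered by $(3/\eps)^{\dim W}$ Euclidean balls of radius $\eps$, so the concentric balls of radius $2\eps$ cover $Z$. For $\zeta$ in such a ball with center $\zeta_0$, round each coordinate of $(\zeta-\zeta_0)/2\eps$ toward zero. The result is a point of $\ZZ^{nd}$ whose coordinates have absolute values summing to at most $nd$. There are at most $2^{nd}\binom{2nd}{nd}\leq8^{nd}$ such points, and two vectors with the same rounding are within $4\eps$ in $\|\cdot\|_\infty$.
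\end{proof}

\section{Proof of the Main Theorem}

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countable sofic group with sofic approximation $\Sigma$, acting by continuous automorphisms on a compact metrizable group $X$. Then for all $1\leq p\leq\infty$,
\[\mdim_\Sigma(X,\Gamma)=\mdim_{\Sigma,M,p}(X,\Gamma)=\vr(\cM(X)).\]
Moreover, there is a compatible bi-invariant metric $\theta$ on $X$ such that
\begin{equation}\label{E:attained}
\lim_{\eps\to0}\frac{h_p(\eps,\theta)}{\log(1/\eps)}=\vr(\cM(X))\qquad(1\leq p\leq\infty).
\end{equation}
If $N\in\cN$ satisfies $\bigcap_{s\in\Gamma}sN=\{e\}$, then \eqref{E:attained} also holds for $\theta=\Delta^N$.
\end{theorem}

When $X=\widehat A$ and $N$ is the common kernel of a finite generating set of $A$, the last assertion gives the second statement of \cite[Theorem 5.1]{Hayes}.

\begin{proof}
Write $\cM=\cM(X)$ and $R=\vr(\cM)$. We define microstates using $\rho=\rho^t$ for some fixed $t$.

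\medskip
\emph{The upper bound.} We may assume $R<\infty$. We first show that for every $N\in\cN$,
\begin{equation}\label{E:upper}
\limsup_{\eps\to0}\frac{h_\infty(\eps,\Delta^N)}{\log(1/\eps)}\leq R.
\end{equation}
Let $a=(a_1,\dots,a_n)$ be a basis of $\fg_N^*$, and let $\kappa>0$. By Lemma \ref{L:presentation}, there is a partial presentation $(b,f)$ of $a$ with $r(f)\leq R+\kappa$. Write its entries as $f_{mj}=\sum_{s\in F}f_{mj}(s)s$ with $F\subseteq\Gamma$ finite.

Each germ $\widetilde{b_j}$ vanishes at the identity. So we can choose continuous functions $\beta_j\colon X\to\RR$ with these germs and with $\sum_j\beta_j^2\leq1$. By Lemma \ref{L:germ} and \eqref{E:Lip}, there is a neighborhood $U$ of the identity such that, for $x,y\in U$ and every row $m$,
\begin{equation}\label{E:local}
\sum_{j,s}f_{mj}(s)\beta_j(s^{-1}x)=0,\qquad\Delta^N(x,y)\leq C\max_{j\leq n}|\beta_j(x)-\beta_j(y)|.
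\end{equation}
Partition $X$ into finitely many sets $P$ with $P^{-1}P\subseteq U$, and let $K$ be their number. The constants $C$ and $K$ do not depend on the scale $\eps$.

Let $0<\eps<1$, and let $\eta$ be given by Proposition \ref{P:linear}(b). Suppose that $\phi\in\Map(\rho,F,2\delta,\sigma_i)$ takes values in $U$, and put $\xi_j=\beta_j\circ\phi$. Then $\|\xi\|_2\leq1$, and by \eqref{E:local},
\[(\sigma_i(f)\xi)_m(v)=\sum_{j,s}f_{mj}(s)\big[\beta_j(\phi(\sigma_i(s)^{-1}v))-\beta_j(s^{-1}\phi(v))\big].\]
With $v=\sigma_i(s)w$, the bracket is the difference of the values of $x\mapsto\beta_j(s^{-1}x)$ at $s\phi(w)$ and at $\phi(\sigma_i(s)w)$. This function is bounded and uniformly continuous. By Chebyshev's inequality, we can therefore choose $\delta$, independently of $i$ and $\phi$, so that $\|\sigma_i(f)\xi\|_2\leq\eta$. Proposition \ref{P:linear}(b), Lemma \ref{L:cover} and \eqref{E:local} now show that, for large $i$, all such $\phi$ are covered by at most
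\[8^{nd_i}(3/\eps)^{(R+2\kappa)d_i}\]
sets of $\Delta^N_\infty$-diameter at most $4C\eps$.

Next divide $\Map(\rho,F,\delta,\sigma_i)$ into at most $K^{d_i}$ classes, according to the part $P$ that contains each value. Fix $\psi$ in one class. For $\phi$ in the same class, the pointwise product $\psi^{-1}\phi$ takes values in $U$. It lies in $\Map(\rho,F,2\delta,\sigma_i)$, because $\rho$ is bi-invariant and $\Gamma$ acts by automorphisms. Finally, $\phi\mapsto\psi^{-1}\phi$ is an isometry for $\Delta^N_\infty$. Hence
\[h_\infty(4C\eps,\Delta^N)\leq\log(8^nK)+(R+2\kappa)\log(3/\eps).\]
Letting $\eps\to0$ and then $\kappa\to0$ proves \eqref{E:upper}.

Now choose $1>t'_1>t'_2>\cdots$ tending to $0$ so that $h_\infty(\eps,\Delta^{N_k})\leq(R+1/k)\log(1/\eps)$ for $\eps\leq t'_k$. Put $\theta=\rho^{t'}$. If $t'_{k+1}<\eps\leq t'_k$, then \eqref{E:sandwich} gives $h_\infty(\eps,\theta)\leq h_\infty(\eps,\Delta^{N_k})$. So \eqref{E:upper} also holds with $\theta$ in place of $\Delta^N$.

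\medskip
\emph{The lower bound.} Let $a=(a_1,\dots,a_n)$ be a basis of $\fg_{N_k}^*$. By \eqref{E:coLip} and \eqref{E:sandwich}, there are $c,\lambda>0$ such that
\begin{equation}\label{E:expand}
\rho(\exp\zeta,\exp\zeta')\geq\lambda\max_j|a_j(\zeta-\zeta')|\qquad\text{if all }|a_j(\zeta)|,|a_j(\zeta')|\leq c.
\end{equation}
Let $F\subseteq\Gamma$ be finite and let $\delta,\kappa>0$. By \eqref{E:sandwich} there is $N'\in\cN$ with $\rho\leq\Delta^{N'}+\delta/2$. Let $(\alpha_m)$ be a basis of $\fg_{N'}^*$. Let $B$ be a finite-dimensional subspace of $\cM$ containing all $a_j$, all $\alpha_m$, and all $s^{-1}\alpha_m$ with $s\in F$. Extend $a$ to a basis $b=(b_1,\dots,b_l)$ of $B$. Expanding $s^{-1}\alpha_m$ and $\alpha_m$ in this basis turns each identity
\[s\cdot(s^{-1}\alpha_m)-\alpha_m=0\qquad(s\in F)\]
into a relation among the $b_j$. Let $f$ be the matrix with these relations as rows. Then $(b,f)$ is a partial presentation of $a$, so $r(f)\geq\vr(a|\cM)$.

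Fix a linear complement of $B$ in $\cM$. For $\xi\in(\RR^{d_i})^l$, let $\zeta_\xi(v)\in\fg$ be the functional on $\cM$ that vanishes on this complement and takes the value $\xi_j(v)$ at $b_j$. Put $\phi_\xi(v)=\exp\zeta_\xi(v)$; this depends continuously on $\xi$. The component of $\sigma_i(f)\xi$ indexed by $(s,m)$, evaluated at $\sigma_i(s)v$, equals
\[\alpha_m\big(s\zeta_\xi(v)-\zeta_\xi(\sigma_i(s)v)\big).\]
Thus \eqref{E:Lip} gives a constant $C'$, depending only on $N'$ and $(\alpha_m)$, such that
\[\rho_2(\phi_\xi\circ\sigma_i(s),s\phi_\xi)\leq C'\|\sigma_i(f)\xi\|_2+\delta/2\qquad(s\in F).\]

Take $\tau$ from Proposition \ref{P:linear}(a), choose $\eta$ with $C'\eta c\sqrt n/\tau\leq\delta/2$, and take the resulting $W$ for large $i$. Then $\xi\mapsto\|E\xi\|_\infty$ is a norm on $W$. Let $D$ be its closed ball of radius $c$. For $\xi\in D$ we have $\|\xi\|_2\leq c\sqrt n/\tau$, so $\phi_\xi\in\Map(\rho,F,\delta,\sigma_i)$. By \eqref{E:expand},
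\[\rho_\infty(\phi_\xi,\phi_{\xi'})\geq\lambda\|E(\xi-\xi')\|_\infty\qquad(\xi,\xi'\in D).\]
It follows from \eqref{E:Gromov} that
\[\wdim_{\lambda c/2}(\Map(\rho,F,\delta,\sigma_i),\rho_\infty)\geq\dim W\geq(\vr(a|\cM)-\kappa)d_i.\]
The scale $\lambda c/2$ is independent of $F,\delta,\kappa$. Hence $\mdim_\Sigma(X,\Gamma)\geq\vr(a|\cM)$. As $k\to\infty$, the submodules generated by $1\otimes\fg_{N_k}^*$ increase to $L(\Gamma)\otimes\cM$, so $\mdim_\Sigma(X,\Gamma)\geq R$.

The two bounds and \eqref{E:comparison} prove all the assertions. For the last one, note that $\Delta^N$ is dynamically generating when $\bigcap_s sN=\{e\}$.
\end{proof}

The rank can be written out in terms of the structure of $X$.

\begin{cor}
Let $X^0$ be the identity component of $X$, and let $A$ be the group of continuous characters $X^0\to\TT$. Let $J$ be a set of representatives for the $\Gamma$-orbits of simple ideals $\fs$ of $\fg$, and let $\Gamma_\fs$ be the stabilizer of $\fs$. Then the common value in Theorem \ref{T:main} is
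\[\vr(A)+\sum_{\fs\in J}\frac{\dim\fs}{|\Gamma_\fs|},\]
where a term with infinite stabilizer is zero.
\end{cor}

\begin{proof}
Each $\fg_N$ is the direct sum of its center and its simple ideals. The surjections $\fg_{N'}\to\fg_N$ map center onto center, and map each simple ideal to zero or isomorphically onto a simple ideal. Differentiating characters identifies $\RR\otimes A$ with the functionals that vanish on commutators. Therefore
\[\cM(X)\cong(\RR\otimes A)\oplus\bigoplus_{\fs\in J}\RR(\Gamma)\otimes_{\RR(\Gamma_\fs)}\fs^*.\]
Induction preserves rank \cite[Theorem 6.29]{Luck}. The rank of the finitely generated $\RR(\Gamma_\fs)$-module $\fs^*$ is the von Neumann dimension of $\Hom_{\RR(\Gamma_\fs)}(\fs^*,\ell^2(\Gamma_\fs))$. This is $\dim\fs/|\Gamma_\fs|$ for finite $\Gamma_\fs$. For infinite $\Gamma_\fs$ it is zero, since $\ell^2(\Gamma_\fs)$ has no nonzero finite-dimensional invariant subspace.
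\end{proof}

\section{Failure of Equality for General Actions}

In this section $\Gamma=\ZZ^d$ and $Q_n=\{0,\dots,n-1\}^d$. For a continuous pseudometric $\theta$ on a $\Gamma$-space $X$, let $\theta_{n,p}(x,y)$ be the $\theta_p$-distance between $(ax)_{a\in Q_n}$ and $(ay)_{a\in Q_n}$. With $\rho$ a compatible metric, put
\[\mdim(X)=\sup_{\eps>0}\limsup_{n\to\infty}\frac{\wdim_\eps(X,\rho_{n,\infty})}{n^d},\qquad
\mdim_p(X,\theta)=\liminf_{\eps\to0}\limsup_{n\to\infty}\frac{\log S_\eps(X,\theta_{n,p})}{n^d\log(1/\eps)}.\]
Thus $\mdim(X)$ and $\mdim_\infty(X,\rho)$ are the invariants of Lindenstrauss and Weiss. For every $\Sigma$, the numbers $\mdim(X)$ and $\mdim_p(X,\rho)$ agree with their sofic counterparts (\cite[Theorems 3.1 and 5.1]{Li}, \cite[Theorem 2.24]{Hayes}).

\begin{theorem}\label{T:counter}
Let $d\geq1$ and $m\geq4$ be integers. There is a free action of $\ZZ^d$ on a compact metrizable space $X$ such that
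\[\mdim(X)=0,\qquad\mdim_p(X,\rho)\geq\frac{m-2}{2}\]
for every compatible metric $\rho$ and all $1\leq p\leq\infty$. This action is not an inverse limit of actions of finite topological entropy.

There is also an action of $\ZZ^d$, free away from one fixed point, with $\mdim(X)=0$ and $\mdim_p(X,\rho)=\infty$ for all $\rho$ and $p$.
\end{theorem}

\subsection{Index and Covering Numbers}

Let $q$ be a prime, $G=\ZZ/q$ and $\omega=e^{2\pi i/q}$. We write $T$ for the action of $1\in G$.

\begin{definition}
For a compact metrizable $G$-space $Y$, let $\ind(Y)$ be the least $k\geq0$ for which there is a continuous map $h\colon Y\to\CC^k\setminus\{0\}$ with $h(Ty)=\omega h(y)$. If there is no such $k$, put $\ind(Y)=\infty$. Note that $\ind(\emptyset)=0$.
\end{definition}

Let $G$ act on $(\CC^m)^G$ by $(Ty)(t)=y(t+1)$. Write $|\cdot|$ for the Euclidean norm on $\CC^m$, and put $\|y\|_2^2=\frac1q\sum_t|y(t)|^2$. Let
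\[V=\Big\{y\in(\CC^m)^G:\sum_ty(t)=0\Big\},\qquad S=\{y\in V:\max_t|y(t)|=1\}.\]
Then $S$ is a sphere of dimension $2m(q-1)-1$. Dold's form of the Borsuk--Ulam theorem \cite[Section 6.2]{Mat} says that an $n$-connected $G$-space has no equivariant map to a free $G$-complex of dimension at most $n$. Hence
\begin{equation}\label{E:BU}
\ind(S)\geq m(q-1).
\end{equation}

\begin{lemma}\label{L:index}
Let $Y$ be a compact metrizable $G$-space.
\begin{enumerate}
\item[(a)] If $Z\subseteq Y$ is closed and invariant, there is a compact invariant set $Y'\subseteq Y\setminus Z$ with $\ind(Y)\leq\ind(Z)+\ind(Y')$.
\item[(b)] Let $\nu\colon Y\to\ZZ$ be invariant and upper semicontinuous, with at most $k$ values. Suppose that every compact invariant set on which $\nu$ is constant has index at most $1$. Then $\ind(Y)\leq k$.
\item[(c)] Let $B\subseteq Y$ be closed and put $J(y)=\{t\in G:T^ty\in B\}$. If $1\leq|J(y)|\leq k<q$ for all $y\in Y$, then $\ind(Y)\leq k$.
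\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $\ind(Z)<\infty$. Take a map $h$ that realizes $\ind(Z)$. Extend it to $Y$ by Tietze's theorem, and replace the extension by $\frac1q\sum_t\omega^{-t}h\circ T^t$, which is equivariant and unchanged on $Z$. Put $Y'=h^{-1}(0)$. If $\ind(Y')<\infty$, extend in the same way a map $h'$ that realizes $\ind(Y')$. Then $(h,h')$ has no zero on $Y$.

(b) Apply (a) to the closed set on which $\nu$ is largest, and induct on $k$.

(c) Since $B$ is closed, $J(y')\subseteq J(y)$ for all $y'$ near $y$. So $\nu=|J|$ is upper semicontinuous, and $J$ is locally constant on any set where $\nu$ is constant. On such a set, $h(y)=\sum_{t\in J(y)}\omega^{-t}$ is continuous. We have $h(Ty)=\omega h(y)$ because $J(Ty)=J(y)-1$. Also $h(y)\neq0$, because $\emptyset\neq J(y)\neq G$ and the minimal polynomial of $\omega^{-1}$ is $1+x+\dots+x^{q-1}$. Now apply (b).
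\end{proof}

The next lemma converts index into metric information. It uses the fact that the moduli of Fourier coefficients are invariant under $G$.

\begin{lemma}\label{L:Fourier}
Let $Y$ be a compact metrizable $G$-space, and let $K$ be an integer with $q\leq K<\ind(Y)$. Let $F\colon Y\to(\CC^m)^G$ be continuous and equivariant. Suppose that the orthogonal projection of $F(y)$ onto $V$ has $\|\cdot\|_2$-norm greater than $1/2$ for every $y$. If $F(Y)$ is covered by sets of $\|\cdot\|_2$-diameters $\eps_1,\eps_2,\dots$, then
\[\sum_j(10\sqrt m\,\eps_j)^K\geq2^{-mq}.\]
\end{lemma}

\begin{proof}
Let $I=(G\setminus\{0\})\times\{1,\dots,m\}$, with any linear order. For $\iota=(s,l)\in I$ put
\[\widehat F_\iota(y)=q^{-1/2}\sum_{t\in G}\omega^{-st}F(y)(t)_l.\]
Then $\widehat F_\iota(Ty)=\omega^s\widehat F_\iota(y)$. By Parseval's identity, $\sum_\iota|\widehat F_\iota(y)|^2>q/4$. So for every $y$, some $|\widehat F_\iota(y)|$ exceeds $c=1/(2\sqrt m)$.

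Fix $r\in[0,c]^I$, and let $\nu(y)$ be the number of $\iota$ with $|\widehat F_\iota(y)|=r_\iota$. This function is invariant and upper semicontinuous. Consider a compact invariant set on which $\nu$ is constant. There the set of $\iota$ with equality is locally constant. Hence the set
\[\{\iota:|\widehat F_\iota(y)|>r_\iota\}\]
is locally constant too, and it is nonempty and unchanged when $y$ is replaced by $Ty$. Let $\iota=(s,l)$ be its first element, and let $1\leq s'<q$ be the inverse of $s$ modulo $q$. Then $h(y)=\widehat F_\iota(y)^{s'}$ is continuous and nonzero, and $h(Ty)=\omega h(y)$. By Lemma \ref{L:index}(b), $\nu$ takes more than $K$ values. In particular, $\nu(y)\geq K$ for some $y$.

Thus for every $r\in[0,c]^I$ there are $y\in Y$ and $J\subseteq I$, with $|J|=K$, such that $r_\iota=|\widehat F_\iota(y)|$ for all $\iota\in J$. Fix $J$, and let $F(y)$ range over the $j$th set of the cover. By Parseval's identity, the vectors $(|\widehat F_\iota(y)|)_{\iota\in J}$ lie in a Euclidean ball of radius $\eps_j\sqrt q$ in $\RR^J$. This ball has volume at most
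\[(2\pi e/K)^{K/2}(\eps_j\sqrt q)^K\leq(5\eps_j)^K.\]
There are at most $2^{mq}$ choices of $J$. Comparing volumes in $[0,c]^I$ gives $1\leq2^{mq}\sum_j(5\eps_j/c)^K$.
\end{proof}

\subsection{The Construction}

Enumerate the nonzero elements of $\Gamma$ as $\gamma_1,\gamma_2,\dots$. Let $A_0$ be the unit sphere of $\CC^m$, and let $\KK$ be the torus $\CC^m/(4\ZZ+4i\ZZ)^m$. Fix embeddings of both spaces in cubes. We construct compact alphabets $A_k\subseteq[0,1]^{D_k}$ and closed sets $X_k\subseteq A_k^\Gamma$ that are invariant under the shift $(ax)(b)=x(a+b)$. We start with $X_0=A_0^\Gamma$.

For $k\geq1$ put
\[r_k=2^{k+1}m,\qquad n_k=kr_k,\qquad I_k=\{1,\dots,D_{k-1}\}\times Q_{n_k}.\]
Let $P_k$ be the set of points of $[0,1]^{I_k}$ that have fewer than $r_k$ coordinates outside $\frac1k\ZZ$. It is a compact polyhedron of dimension less than $r_k$. Put $A_k=A_{k-1}\times\KK\times P_k$, with the product embedding in a cube. Let $X_k$ consist of the triples $(x,z,w)\in X_{k-1}\times\KK^\Gamma\times P_k^\Gamma$ such that, for all $a\in\Gamma$,
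\begin{gather}
z(a+\gamma_k)-z(a)=u(a)\quad\text{in }\KK,\label{E:z}\\
\big\|w(a)-(x(a+b))_{b\in Q_{n_k}}\big\|_\infty\leq2/k.\label{E:w}
\end{gather}
Here and below, $u\in A_0^\Gamma$ denotes the $X_0$-component of a point.

The projection $X_k\to X_{k-1}$ is onto. Indeed, \eqref{E:z} can be solved along each coset of $\ZZ\gamma_k$, and each $w(a)$ can be taken to be a nearest grid point. Let $X=\varprojlim X_k$. Then $X$ maps onto every $X_k$.

\begin{lemma}\label{L:zero}
The action on $X$ is free, and $\mdim(X)=0$.
\end{lemma}

\begin{proof}
If $\gamma_k$ fixed a point, \eqref{E:z} would give $u(0)=0$ in $\KK$. This is impossible, since $|u(0)|=1$.

Let $\rho$ be a compatible metric and let $\eps>0$. There are $k_0$, $\eta>0$ and a finite set $L\subseteq\Gamma$ such that two points of $X$ are within $\eps$ whenever their $A_{k_0}$-coordinates differ by at most $\eta$ on $L$. Take any $k>k_0$ with $4/k\leq\eta$. As $n\to\infty$, the set $Q_n+L$ is covered by $(1+o(1))(n/n_k)^d$ translates $a+Q_{n_k}$. Map each point of $X$ to the list of the corresponding values $w(a)\in P_k$ at level $k$. By \eqref{E:w}, the fibers have $\rho_{n,\infty}$-diameter at most $\eps$. Hence
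\[\limsup_{n\to\infty}\frac{\wdim_\eps(X,\rho_{n,\infty})}{n^d}\leq\frac{r_k}{n_k^d}\leq\frac1k.\]
Now let $k\to\infty$.
\end{proof}

Although $X$ is free, each $X_k$ has families of periodic points of large index. The reason is that the variables $w(a)$ at different sites are chosen separately. General position then confines the obstruction to choosing them to a small fraction of each orbit.

\begin{lemma}\label{L:periodic}
Let $k\geq0$, and let $\pi\colon\Gamma\to G=\ZZ/q$ be a homomorphism with $\pi(\gamma_j)\neq0$ for $1\leq j\leq k$. Let $\Gamma$ act on $V$ by $ay=T^{\pi(a)}y$. There are a compact $G$-invariant set
\[Y_k\subseteq Y_0=\{y\in V:|y(t)|=1\text{ for all }t\}\]
and a continuous $\Gamma$-equivariant map $\Phi_k\colon Y_k\to X_k$, with $X_0$-component $y\mapsto y\circ\pi$, such that
\[\ind(Y_k)\geq(m-1)(q-1)-q\sum_{j=1}^k2^{-j}>(m-2)q-m.\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:index}(a), there is a compact invariant set $Y'\subseteq S\setminus Y_0$ with $\ind(S)\leq\ind(Y_0)+\ind(Y')$. Lemma \ref{L:index}(c), applied to $\{y\in Y':|y(0)|=1\}$, gives $\ind(Y')\leq q-1$. So $\ind(Y_0)\geq(m-1)(q-1)$ by \eqref{E:BU}. This proves the case $k=0$.

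Suppose that $Y_{k-1}$ and $\Phi_{k-1}$ are given. Define $\alpha\colon Y_{k-1}\to[0,1]^{I_k}$ by $\alpha(y)=\Phi_{k-1}(y)|_{Q_{n_k}}$. Let $H=\{(j+\frac12)/k:0\leq j<k\}$, and let $B\subseteq\RR^{I_k}$ be the set of points with at least $r_k$ coordinates in $H$. This is a finite union of affine subspaces of codimension $r_k$. We claim that there is a continuous map $\psi\colon V\to\RR^{I_k}$ with $\|\psi-\alpha\|_\infty\leq1/k$ on $Y_{k-1}$ and
\begin{equation}\label{E:generic}
|\{t\in G:\psi(T^ty)\in B\}|\leq\frac{2mq}{r_k}=2^{-k}q\qquad(y\in V\setminus\{0\}).
\end{equation}

To see this, regard $V$ as a real vector space, and approximate $\alpha$ to within $1/(2k)$ by a polynomial map $\psi_0$. Let $\mathcal P$ be the finite-dimensional space of polynomial maps $V\to\RR^{I_k}$ of degree less than $q$. For $y\neq0$ the $q$ points $T^ty$ are distinct, so elements of $\mathcal P$ take arbitrary prescribed values at them. Hence, for each $J\subseteq G$, the map
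\[(V\setminus\{0\})\times\mathcal P\to(\RR^{I_k})^J,\qquad(y,\psi_1)\mapsto\big((\psi_0+\psi_1)(T^ty)\big)_{t\in J},\]
is a submersion. Suppose that $|J|r_k>2mq$, so that $|J|r_k>\dim_\RR V$. Then the preimage of $B^J$ is a finite union of submanifolds of dimension less than $\dim\mathcal P$, so its projection to $\mathcal P$ is a null set. Choose a small $\psi_1$ outside these finitely many null sets, and put $\psi=\psi_0+\psi_1$. This proves the claim.

Let $Z$ be the set of $y\in Y_{k-1}$ with $\psi(T^ty)\in B$ for some $t$. It is closed and invariant. By \eqref{E:generic} and Lemma \ref{L:index}(c), $\ind(Z)\leq2^{-k}q$. By Lemma \ref{L:index}(a), there is a compact invariant set $Y_k\subseteq Y_{k-1}\setminus Z$ with
\[\ind(Y_k)\geq\ind(Y_{k-1})-2^{-k}q.\]

It remains to lift $\Phi_{k-1}$ over $Y_k$. The compact set $\psi(Y_k)$ misses $B$. So there is $0<\tau<1/(2k)$ such that, for every $y\in Y_k$, fewer than $r_k$ coordinates of $\psi(y)$ are within $\tau$ of $H$. Choose a continuous nondecreasing function $\varrho\colon\RR\to[0,1]$ that sends each point at distance at least $\tau$ from $H$ to the nearest point of $\{0,\frac1k,\dots,1\}$. It moves points of $[-\frac1k,1+\frac1k]$ by at most $1/k$. Applying $\varrho$ to each coordinate, put
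\[w_y(a)=\varrho(\psi(ay))\in P_k.\]
Then $\|w_y(a)-\alpha(ay)\|_\infty\leq2/k$. By equivariance of $\Phi_{k-1}$, this is \eqref{E:w}.

Finally, $T^{\pi(\gamma_k)}-1$ is invertible on $V$, since $\pi(\gamma_k)\neq0$ and $q$ is prime. Let $z_y(a)$ be the class in $\KK$ of
\[\big((T^{\pi(\gamma_k)}-1)^{-1}y\big)(\pi(a)).\]
Then \eqref{E:z} holds, and $\Phi_k(y)=(\Phi_{k-1}(y),z_y,w_y)$ is continuous and equivariant.
\end{proof}

\subsection{The Lower Bound and Its Applications}

\begin{proposition}\label{P:lower}
Let $f\colon X\to\CC^m$ be continuous, with $|f(x)-u(0)|\leq1/8$ for every $x\in X$, where $u$ is the $X_0$-component of $x$. Put $\theta^f(x,x')=|f(x)-f(x')|$. Then $\mdim_1(X,\theta^f)\geq(m-2)/2$.
\end{proposition}

\begin{proof}
Let $0<\eps\leq1/8$. By the Stone--Weierstrass theorem, there are $k$ and a continuous map $f_k\colon X_k\to\CC^m$ whose pullback to $X$ is uniformly within $\eps$ of $f$. For a prime $q$, put $n=\lceil q^{1/d}\rceil$ and
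\[\pi(a_1,\dots,a_d)=a_1+a_2n+\dots+a_dn^{d-1}\bmod q.\]
Then $\pi(Q_n)=G$, and $n^d/q\to1$ as $q\to\infty$. For large $q$, the integers that define $\pi(\gamma_1),\dots,\pi(\gamma_k)$ are nonzero and smaller than $q$ in absolute value. So Lemma \ref{L:periodic} applies. We take $q$ so large that also $n^d\leq2q$ and $K=(m-2)q-m\geq q$.

Define an equivariant map $F\colon Y_k\to(\CC^m)^G$ by $F(y)(t)=f_k(\Phi_k(T^ty))$. Since $X\to X_k$ is onto, $|F(y)(t)-y(t)|\leq1/4$. Since $y\in V$ and $\|y\|_2=1$, the projection of $F(y)$ onto $V$ has norm at least $3/4$.

For each $y\in Y_k$ choose any $x_y\in X$ lying over $\Phi_k(y)$; no continuity is required. Then
\[|f(ax_y)-F(y)(\pi(a))|\leq\eps\qquad(a\in\Gamma).\]
Suppose that $\theta^f_{n,1}(x_y,x_{y'})\leq\eps$. As $\pi(Q_n)=G$, we get
\[\sum_{t\in G}|F(y)(t)-F(y')(t)|\leq3\eps n^d\leq6\eps q.\]
Each term is at most $5/2$, so $\|F(y)-F(y')\|_2\leq4\sqrt\eps$. Thus $F(Y_k)$ is covered by $S_\eps(X,\theta^f_{n,1})$ sets of diameter at most $4\sqrt\eps$. Lemma \ref{L:Fourier} gives
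\[S_\eps(X,\theta^f_{n,1})\geq2^{-mq}\big(40\sqrt{m\eps}\big)^{-K}.\]
Letting $q\to\infty$, we obtain
\[\limsup_{n\to\infty}\frac{\log S_\eps(X,\theta^f_{n,1})}{n^d}\geq\frac{m-2}{2}\log\frac1\eps-(m-2)\log(40\sqrt m)-m\log2.\]
Divide by $\log(1/\eps)$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:counter}]
By Lemma \ref{L:zero}, $X$ is free and has mean dimension zero. Let $\rho$ be a compatible metric. Lipschitz functions are dense in $C(X)$, so we can choose $f$ in Proposition \ref{P:lower} with $\theta^f\leq L\rho$ for some $L$. Then
\[\mdim_p(X,\rho)\geq\mdim_1(X,\rho)\geq\mdim_1(X,\theta^f)\geq(m-2)/2.\]

If $X$ were an inverse limit of actions of finite entropy, we could choose $f$ to factor through one of them. The entropy of that factor would bound $\limsup_nn^{-d}\log S_\eps(X,\theta^f_{n,1})$ for every $\eps$. This contradicts Proposition \ref{P:lower}.

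For the last assertion, take the one-point compactification of the disjoint union of these examples over all $m\geq4$. For every compatible metric its $p$-metric mean dimension is infinite, as we see by restricting to the pieces. Given $\eps>0$, the point at infinity and all but finitely many pieces form a clopen invariant set of diameter at most $\eps$. The remaining pieces are clopen and have mean dimension zero. So the union has mean dimension zero.
\end{proof}

Our last application concerns the lower rate distortion dimension $\underline{\rdim}(\mu,\rho)$ of an invariant measure $\mu$ for a $\ZZ$-action; see \cite{LT} for its definition. It is monotone in $\rho$. The double variational principle of \cite{LT} states that, under the marker property, $\mdim(X)=\min_\rho\sup_\mu\underline{\rdim}(\mu,\rho)$.

Let $\dim_H(X,\rho_{n,\infty},\eps)$ be the supremum of the $s\geq0$ such that $\sum_j\eps_j^s\geq1$ for every countable cover of $X$ by sets of $\rho_{n,\infty}$-diameters $\eps_j<\eps$. By \cite[Lemma 3.10 and Theorem 3.11]{LT}, every compatible metric dominates a compatible metric $\rho$ for which
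\begin{equation}\label{E:Frostman}
\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\dim_H(X,\rho_{n,\infty},\eps)\leq\sup_\mu\underline{\rdim}(\mu,\rho).
\end{equation}

\begin{cor}\label{C:dvp}
For every $m\geq4$ there is a $\ZZ$-action of mean dimension zero such that $\sup_\mu\underline{\rdim}(\mu,\rho)\geq(m-2)/2$ for every compatible metric $\rho$.
\end{cor}

\begin{proof}
Take $d=1$ and repeat the construction without the variables $z$. The resulting system $X'$ has mean dimension zero by the proof of Lemma \ref{L:zero}. Let $q\geq m$ be prime, let $\pi$ be reduction modulo $q$, and put $K=(m-2)q-m\geq q$. The condition $\pi(\gamma_j)\neq0$ was used only to construct $z$. So the proof of Lemma \ref{L:periodic} gives decreasing sets $Y_k$ and compatible maps $\Phi_k$ for all $k$. These define an equivariant map $\Phi\colon Y\to X'$ on $Y=\bigcap_kY_k$. A map that realizes $\ind(Y)$ extends equivariantly, without zeros, to a neighborhood of $Y$, and hence to some $Y_k$. Therefore $\ind(Y)>K$.

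Let $\rho$ be a compatible metric on $X'$, and choose an $L$-Lipschitz map $f$ within $1/8$ of $u(0)$, with $L\geq1$. Apply Lemma \ref{L:Fourier} to $F(y)(t)=f(\Phi(T^ty))$. Every cover of $X'$ by sets of $\rho_{q,\infty}$-diameters $\eps_j<\eps$ then satisfies
\[\sum_j\eps_j^{K/2}\geq\eps^{-K/2}\sum_j\eps_j^K\geq\big(10L\sqrt{m\eps}\big)^{-K}2^{-mq}.\]
The right side is at least $1$ once $10L\sqrt{m\eps}\leq2^{-m}$, a condition independent of $q$. So the left side of \eqref{E:Frostman} is at least $(m-2)/2$ for every compatible metric on $X'$. The corollary follows from \eqref{E:Frostman} and monotonicity.
\end{proof}

\section{Questions and Conjectures}

The proof of Theorem \ref{T:counter} depends on approximating $\ZZ^d$ by cyclic groups of prime order. It does not produce an example for an arbitrary acting group.

\begin{question}
Does every countably infinite sofic group have an action whose metric mean dimension exceeds its mean dimension?
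\end{question}

Our alphabets $A_k$ have unbounded dimension, and the separate choice of the variables $w(a)$ is essential in \eqref{E:generic}.

\begin{question}
Can the two invariants differ for a subshift of $([0,1]^D)^\ZZ$ with $D$ finite?
\end{question}

Finally, the upper bound in Theorem \ref{T:main} uses the group law to move microstates close to the identity. This step is not available on a homogeneous space.

\begin{question}
Let a sofic group act by automorphisms on a compact metrizable group $X$, preserving a closed subgroup $H$. Do mean dimension and metric mean dimension agree for the action on $X/H$?
\end{question}

\begin{thebibliography}{99}

\bibitem{DL} A.~Dranishnikov and M.~Levin, \emph{A free $\ZZ$-action by isometries on a compact metric space which is not embeddable into a cubical shift}, arXiv:2508.14628.

\bibitem{Gromov} M.~Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps.~I}, Math. Phys. Anal. Geom. \textbf{2} (1999), 323--415.

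\bibitem{GLT} Y.~Gutman, E.~Lindenstrauss and M.~Tsukamoto, \emph{Mean dimension of $\ZZ^k$-actions}, Geom. Funct. Anal. \textbf{26} (2016), 778--817.

\bibitem{GPW} Y.~Gutman, G.~Pessil and X.~Wang, \emph{Double variational principle for dynamical dimension}, arXiv:2612.03908.

\bibitem{Hayes} B.~Hayes, \emph{Metric mean dimension for algebraic actions of sofic groups}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6853--6897; arXiv:1310.4126.

\bibitem{Li} H.~Li, \emph{Sofic mean dimension}, Adv. Math. \textbf{244} (2013), 570--604.

\bibitem{LL1} H.~Li and B.~Liang, \emph{Mean dimension, mean rank, and von Neumann--L\"uck rank}, J. Reine Angew. Math. \textbf{739} (2018), 207--240.

\bibitem{LL2} H.~Li and B.~Liang, \emph{Sofic mean length}, Adv. Math. \textbf{353} (2019), 802--858.

\bibitem{LiLiu} X.~Li and Z.~Liu, \emph{Equivalence of sofic $p$-metric mean dimensions and a tame-metric variational formula}, arXiv:2607.21376.

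\bibitem{Lin} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{89} (1999), 227--262.

\bibitem{LT} E.~Lindenstrauss and M.~Tsukamoto, \emph{Double variational principle for mean dimension}, Geom. Funct. Anal. \textbf{29} (2019), 1048--1109.

\bibitem{LW} E.~Lindenstrauss and B.~Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.

\bibitem{Luck} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, Berlin, 2002.

\bibitem{Mat} J.~Matou\v sek, \emph{Using the Borsuk--Ulam Theorem}, Springer, Berlin, 2003.

\bibitem{Mey} T.~Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem{Shi} R.~Shi, \emph{Finite mean dimension and marker property}, arXiv:2102.12197.

\bibitem{Tsu} M.~Tsukamoto, \emph{Deformation of Brody curves and mean dimension}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1641--1657.

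\bibitem{TTY} M.~Tsukamoto, M.~Tsutaya and M.~Yoshinaga, \emph{$G$-index, topological dynamics and marker property}, arXiv:2012.15372.

\end{thebibliography}

\end{document}
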